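# Koszul complexes of cochains and the Betti numbers of elliptic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A simply connected finite complex is elliptic over a field if the Betti numbers of its loop space grow polynomially. A rationally elliptic complex of dimension $n$ is known to have total Betti number at most $2^n$. We prove the bound $400^n$ over every field. In positive characteristic, no bound depending only on $n$ seems to have been known. More generally, we bound the cohomology of any simply connected finite complex in terms of its dimension and of the growth rate of its loop space homology. It follows that, for a given dimension and a given prime, these growth rates form a discrete set. The proof relies on Koszul complexes of cocycles, which are supplied by the action of the Barratt-Eccles operad on cochains.

## Introduction

This article bounds the cohomology of a finite complex in terms of the growth of the homology of its loop space. The coefficients lie in an arbitrary field $k$.

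A simply connected finite complex $X$ is *$k$-elliptic* if the numbers $\dim H_i(\Omega X;k)$ grow at most polynomially. For $k=\mathbb Q$, the work of J. Friedlander and S. Halperin gives $\dim H^*(X;\mathbb Q)\le 2^n$, where $n=\dim X$ (*cf*. [12], [16]). This inequality links two conjectures on closed simply connected manifolds of non-negative curvature. The first, attributed to R. Bott, predicts that they are elliptic (*cf*. [15]). The second, due to M. Gromov, predicts that their total Betti number over any field is at most $2^n$ (*cf*. [14]).

In characteristic $p$ the link is missing. By theorems of Y. Félix, S. Halperin, J.-M. Lemaire and J.-C. Thomas, the loop space homology of an $\mathbb F_p$-elliptic complex is a finite module over a polynomial algebra on at most $n/2$ variables (*cf*. [7], [9], and the summary in [18]). These theorems do not control the size of the module, nor the Betti numbers of $X$. When $p$ is large with respect to $n$, the commutative models of D. Anick make rational methods available (*cf*. [1]). For the other primes, we know of no earlier bound on $\dim H^*(X;\mathbb F_p)$ in terms of $n$. We show that there is one.

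**Theorem.** *If $X$ is a $k$-elliptic complex of dimension $n$, then $\dim H^*(X;k)\le 400^n$.*

Hence Bott's conjecture over a field implies an exponential bound of the kind predicted by Gromov over that field. Products of $2$-spheres show that no bound can be smaller than exponential. Our base $400$ is certainly too large: we do not prove the bound $2^n$, which remains open in characteristic $p$.

Ellipticity enters only through a radius of convergence. Let $\rho$ be the minimum of $1$ and of the radius of convergence of $\sum_i\dim H_i(\Omega X;k)\,t^i$. The general result reads:

**Theorem.** *Every simply connected finite complex $X$ of dimension $n$ satisfies*
$$\dim H^*(X;k)\le(10^5/\rho)^n .$$
*If $H^*(X;k)$ has Poincaré duality, then $\dim H^*(X;k)\le(400/\sqrt\rho\,)^n$.*

A wedge of $N$ spheres $S^n$ has $N=\rho^{-(n-1)}$, so the exponent of $\rho$ in the first inequality is nearly optimal. For relations between $\rho$ and Betti numbers over $\mathbb Q$, see Y. Félix and J.-C. Thomas [11].

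We give two applications.

**Theorem.** *1) Let $M$ be a closed simply connected $n$-manifold with a smooth Riemannian metric whose geodesic flow has zero topological entropy. Then $\dim H^*(M;k)\le400^n$ for every field $k$.*

*2) Fix $n$, a prime $p$ and $\rho_0>0$. The simply connected finite complexes of dimension at most $n$ with $\rho\ge\rho_0$ over $\mathbb F_p$ have only finitely many associative cochain algebras up to quasi-isomorphism. In particular, there is $\varepsilon(n,p)>0$ such that every simply connected finite complex of dimension at most $n$ has either $\rho=1$ or $\rho\le1-\varepsilon(n,p)$.*

The rational proof depends on a strictly commutative model of $X$. Our substitute is the theorem of C. Berger and B. Fresse that the normalized cochains $N^*(X)$ form an algebra over the Barratt-Eccles operad $\mathcal E$ (*cf*. [2]). The operations of $\mathcal E$ make any family of cocycles commute up to coherent homotopy. This is enough to define the Koszul complex of the family, together with a filtration by powers of the ideal which it generates. We compare this Koszul complex with the Lusternik-Schnirelmann category on one side and with a Postnikov tower on the other. The price for the loss of strict commutativity is the presence of Steenrod operations. It is small when Poincaré series are evaluated near the origin.

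Several ingredients have a history. Estimating Poincaré series at real arguments along a Postnikov tower goes back to J.-P. Serre (*cf*. [24]). The use of the category in a connected cover is modelled on the mapping theorem of Y. Félix and S. Halperin (*cf*. [6]). Our vanishing statement is a relative of a theorem of M. Ginsburg (*cf*. [13]). Exponential bounds for the ranks of homotopy groups in terms of $\rho$ are due to H.-W. Henn, and were sharpened by R. Burklund and A. Senger (*cf*. [17], [3]). The new point in our bound (theorem 3.1.1) is that its constant depends on the category alone.

Section 0 fixes notation. The Koszul complexes are constructed in section 1. Section 2 applies them to the connected covers of a space. The theorems above are proved in section 3.

**Contents**

0\. Conventions

1\. The Koszul complexes
 1.1. The Koszul complex of a family of cocycles
 1.2. Some proofs

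2\. The connected covers
 2.1. The classes which vanish on the fibre
 2.2. The fundamental inequality

3\. On growth and Betti numbers
 3.1. The ranks of the homotopy groups
 3.2. The applications

## §0. Conventions

**0.1. *On Poincaré series.*** Betti numbers depend only on the characteristic, so we take $k=\mathbb F_p$ or $k=\mathbb Q$. For a space or a cochain complex $M$, we set $P_M(t)=\sum_i\dim H^i(M)\,t^i$. The relation $P\preccurlyeq Q$ means inequality coefficient by coefficient. The complex $M[-d]$ is $M$ with its degrees raised by $d$.

**0.2. *On spaces.*** Throughout, $X$ is a simply connected CW-complex with finitely generated homology groups. We write
$$\pi_e=\pi_e(X),\qquad r_e=\dim\pi_e\otimes k ,$$
and we define $\rho$ as in the introduction. If $X$ is finite, then $\rho>0$, because $H_*(\Omega X)$ is a subquotient of a finitely generated tensor algebra.

We have $\operatorname{cat}X\le m$ if $X$ is covered by $m+1$ open sets whose inclusions in $X$ are null-homotopic. If $X$ has dimension $n$, then $\operatorname{cat}X\le n/2$ (*cf*. [5, Chapter 1]).

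**0.3. *On Postnikov towers.*** For a fibration $Y'\to Y\to Y''$ in which $\pi_1Y''$ acts trivially on $H^*(Y')$, the Serre spectral sequence gives $P_Y\preccurlyeq P_{Y'}P_{Y''}$.

Let $Y$ be a simply connected space or a connected loop space, of finite type, with Postnikov sections $Y_{\le e}$. The fibrations $K(\pi_eY,e)\to Y_{\le e}\to Y_{\le e-1}$ give
$$P_Y\preccurlyeq\prod_eP_{K(\pi_eY,e)}.\tag{a}$$
The fibrations $Y_{\le e}\to Y_{\le e-1}\to K(\pi_eY,e+1)$ give
$$P_{Y_{\le c}}\preccurlyeq P_Y\cdot\prod_{e>c}P_{K(\pi_eY,e+1)}.\tag{b}$$
Only finitely many factors contribute to each degree.

**0.4. *On Hopf algebras.*** Let $H$ be a connected graded commutative Hopf algebra of finite type. Let $V\subset H^d$ be a space of primitive elements, of dimension $v$. The subalgebra $S$ generated by $V$ is a sub-Hopf algebra, so $H$ is a free $S$-module. By Borel's theorem, $V$ has a basis $x_1,\dots,x_v$ such that
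$$S=\bigotimes_{i=1}^v k[x_i]/(x_i^{q_i}),\qquad2\le q_i\le\infty$$
(*cf*. [22, Theorems 4.4 and 7.11]). In particular, the Poincaré series of $H$ dominates $(1+t^d)^v$.

**0.5. *On cochain algebras and their modules.*** By [2], the normalized singular cochains $N^*(Y)$ form an algebra over the $E_\infty$-operad $\mathcal E$, naturally in $Y$, and this structure extends the cup-product.

We use the following consequences (*cf*. [20, Part V], [21, Section 4.5]). The derived $\infty$-category of modules over an $\mathcal E$-algebra $A$ is stable and symmetric monoidal. Its tensor product $\otimes_A$ preserves colimits in each variable, and is computed by the derived tensor product over the underlying associative algebra. Extension of scalars along a morphism of $\mathcal E$-algebras is a symmetric monoidal functor. All tensor products and colimits below are derived.

## §1. The Koszul complexes

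### 1.1. The Koszul complex of a family of cocycles

**1.1.1. *The construction.*** Let $A$ be an $\mathcal E$-algebra. A class $x\in H^d(A)$ defines a morphism of $A$-modules $A[-d]\to A$, whose cofibre we denote by $A/x$. The *Koszul complex* of $x_1,\dots,x_v\in H^d(A)$ is the module
$$K(A)=A/x_1\otimes_A\cdots\otimes_AA/x_v .$$

**1.1.2. *Example.*** For $v=2$, the module $K(A)$ has four generators $1,y_1,y_2,y_{12}$, with
$$\delta y_i=x_i,\qquad\delta y_{12}=x_1y_2\pm x_2y_1\pm x_1\smile_1x_2 .$$
The last term is the value of an operation of $\mathcal E(2)$ of degree one. It is needed for the relation $\delta^2=0$. Longer families involve the higher operations of $\mathcal E$ in the same way.

Here is the main result of this section.

**1.1.3. Theorem.** *Let $F$ be a space of finite type, covered by open sets $F_0,\dots,F_m$, and let $A=N^*(F)$. Assume that $x_1,\dots,x_v\in H^d(F)$, where $d\ge2$, restrict to zero on each $F_i$. Then*
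$$P_F(t)\preccurlyeq P_{K(A)}(t)\cdot\sum_{j=0}^m\binom{v+j-1}{j}t^{jd}.$$

The hypothesis implies that all products of $m+1$ of the classes $x_i$ vanish. The theorem is a derived form of this fact, and we obtain it from a derived form of the powers of the ideal $(x_1,\dots,x_v)$.

**1.1.4. *The tower of powers.*** Let $T_i$ be the tower
$$\cdots\xrightarrow{x_i}A[-2d]\xrightarrow{x_i}A[-d]\xrightarrow{x_i}A ,$$
so that $T_i(j)=A[-jd]$. We regard $\mathbb N^v$ as a poset with arrows $\alpha+\epsilon_i\to\alpha$, where the $\epsilon_i$ are the basis vectors. For $S\subset\{1,\dots,v\}$, we put $\epsilon_S=\sum_{i\in S}\epsilon_i$. The tensor product gives a diagram
$$D(\alpha)=T_1(\alpha_1)\otimes_A\cdots\otimes_AT_v(\alpha_v)$$
on this poset. For $j\ge0$, we set
$$T^j=\operatorname*{colim}_{|\alpha|\ge j}D(\alpha),$$
and we let $\tau_j:T^{j+1}\to T^j$ be the natural morphism. Since $0$ is terminal in $\mathbb N^v$, we have $T^0=A$.

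The theorem is the combination of three statements.

**1.1.5. Assertion:** *The cofibre of $\tau_j$ is a sum of $\binom{v+j-1}{j}$ copies of $K(A)[-jd]$.*

**1.1.6. Assertion:** *Let $A\to B$ be a morphism of $\mathcal E$-algebras which kills the classes $x_i$. Then $\tau_j\otimes_AB$ is a null morphism of $B$-modules, for all $j\ge0$.*

**1.1.7. Assertion:** *Under the hypothesis of theorem 1.1.3, the composite $T^{m+1}\to T^0$ is zero in cohomology.*

Indeed, by 1.1.7, the space $H^*(F)$ embeds in the cohomology of the cofibre of $T^{m+1}\to T^0$. By 1.1.5, the Poincaré series of this cofibre is dominated by the right-hand side of theorem 1.1.3.

### 1.2. Some proofs

**1.2.1. *Proof of assertion 1.1.5.*** We pass from $T^{j+1}$ to $T^j$ by adjoining the objects $\alpha$ with $|\alpha|=j$, between which there is no arrow. Each of them contributes to the cofibre of $\tau_j$ the cofibre of
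$$\operatorname*{colim}_{\beta>\alpha}D(\beta)\to D(\alpha).$$
The punctured cube $\{\alpha+\epsilon_S,\ S\ne\emptyset\}$ is cofinal in the set of the $\beta>\alpha$. So this contribution is the total cofibre of the cube $S\mapsto D(\alpha+\epsilon_S)$. This cube is a tensor product of arrows, and its total cofibre is the tensor product of their cofibres, namely $K(A)[-jd]$.

**1.2.2. *Proof of assertion 1.1.6.*** A tower is determined up to equivalence by the homotopy classes of its successive maps. Hence $T_i\otimes_AB$ is obtained, by extension of scalars from $k$ to $B$, from a tower of graded vector spaces with zero maps. It follows that $D\otimes_AB\simeq B\otimes_kD_0$, where $D_0$ is a diagram of graded vector spaces with zero maps.

The diagram $D_0$ is a sum of shifts of the diagrams $k_\alpha$, which have the value $k$ at $\alpha$ and $0$ elsewhere. Since $k$ is a field, it suffices to prove that
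$$\operatorname*{colim}_{|\beta|\ge j+1}k_\alpha\to\operatorname*{colim}_{|\beta|\ge j}k_\alpha$$
is zero in homology. For $\alpha=0$, the source vanishes.

Assume $\alpha\ne0$. The diagram $k_\alpha$ has a Koszul resolution by the free diagrams on the objects $\alpha-\epsilon_S$, placed in homological degree $|S|$, where $S$ runs over the subsets of the support of $\alpha$. The colimit over $\{|\beta|\ge j\}$ of the free diagram on $\gamma$ is $k$ if $|\gamma|\ge j$, and $0$ otherwise.

Let $C$ be the augmented chain complex of the simplex spanned by the support of $\alpha$, with the face $S$ in degree $|S|$. Our map is therefore the inclusion
$$C_{\le|\alpha|-j-1}\subset C_{\le|\alpha|-j}.$$
Since $C$ is acyclic, every cycle of the source is a boundary in the target.

**1.2.3. *Proof of assertion 1.1.7.*** Put $O_i=F_0\cup\dots\cup F_i$ and $O_{-1}=\emptyset$. We have cofibre sequences of $A$-modules
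$$L_i\to N^*(O_i)\to N^*(O_{i-1}).$$
By excision, $L_i\simeq N^*(F_i,F_i\cap O_{i-1})$. So $L_i$ is the restriction of a module over $N^*(F_i)$, and assertion 1.1.6 shows that $\tau_j\otimes_AL_i$ is null for all $j$.

We claim that $T^{j+i+1}\otimes_AN^*(O_i)\to T^j\otimes_AN^*(O_i)$ is zero in cohomology, for all $j\ge0$. We argue by induction on $i$, the case $i=-1$ being trivial. Take a class in the source, and let $z$ be its image in $H^*(T^{j+1}\otimes_AN^*(O_i))$. By induction, $z$ restricts to zero on $O_{i-1}$. Thus $z$ comes from $H^*(T^{j+1}\otimes_AL_i)$, and $\tau_j$ kills it.

The assertion is the case $i=m$, $j=0$. Theorem 1.1.3 is now established.

## §2. The connected covers

### 2.1. The classes which vanish on the fibre

We first measure the contribution of the Steenrod operations.

**2.1.1. Lemma.** *Let $\pi$ be a finitely generated abelian group and $r=\dim\pi\otimes k$. For $e\ge1$ and $0<t\le1/4$, we have*
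$$\log P_{K(\pi,e)}(t)\le2\,r\,t^e .$$

*Proof:* We may assume that $\pi$ is cyclic and $r=1$. Over $\mathbb Q$, the fundamental class generates the cohomology algebra. Over $\mathbb F_p$, this algebra is generated by the fundamental class and by its images under admissible monomials in Steenrod operations and Bocksteins, the first Bockstein applied being possibly of higher order (*cf*. [24], [4]).

A monomial of degree $j\ge1$ is determined by the sequence of the degrees of its factors. There are at most $2^{j-1}$ such sequences. A generator of degree $i\ge1$ contributes at most $-\log(1-t^i)\le t^i/(1-t)$ to the logarithm of the series. Therefore
$$\log P_{K(\pi,e)}(t)\le\frac{t^e}{1-t}\Bigl(1+\frac t{1-2t}\Bigr)=\frac{t^e}{1-2t}\le2t^e .$$

**2.1.2. *The notation.*** Fix $d\ge2$. Let $F$ be the homotopy fibre of $X\to X_{\le d-1}$. It is $(d-1)$-connected, and $\dim H^d(F)=r_d$. We have a fibration
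$$G\to F\to X,\qquad G=\Omega X_{\le d-1}.$$
We set
$$V_d=\ker\bigl(H^d(F)\to H^d(G)\bigr),\qquad v_d=\dim V_d .$$

Over $\mathbb Q$, we have $v_d=r_d$. This fails in characteristic $p$, because a homotopy class may be detected by a Steenrod operation on a class of lower degree. The next lemma limits the defect.

**2.1.3. Lemma.** *We have*

*1) $v_d\le\dim H^{d-1}(\Omega X)$;*

*2) $r_d-v_d\le9\sum_{e<d}4^{d-e}r_e$.*

*Proof:* 1) The fibration $\Omega F\to\Omega X\to G$ is the pull-back of the path fibration of $F$ along $G\to F$. The suspension $\sigma:H^d(F)\to H^{d-1}(\Omega F)$ is an isomorphism onto the lowest reduced cohomology group of the fibre. In the Serre spectral sequence, the only possible differential on $\sigma x$ is the transgression, and its value is the restriction of $x$ to $G$. Hence the classes of $\sigma V_d$ extend to $\Omega X$.

2) The composite $G\to F\to K(\pi_d,d)$ is, up to sign, the loop map of the Postnikov invariant $X_{\le d-1}\to K(\pi_d,d+1)$. So the image of $H^d(F)$ in $H^d(G)$ consists of primitive elements. It has dimension $w=r_d-v_d$, and paragraph 0.4 gives $(1+t^d)^w\preccurlyeq P_G(t)$.

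We evaluate at $t=1/4$. Inequality 0.3(a) and lemma 2.1.1 give
$$w\log(1+4^{-d})\le2\sum_{e<d}r_e4^{1-e}.$$
We conclude with $\log(1+4^{-d})\ge\frac89\,4^{-d}$.

### 2.2. The fundamental inequality

The classes of $V_d$ behave like the variables of a polynomial ring, and the first homotopy groups which can impose relations on them lie in degree $2d-1$. If the category is small, then there must be many relations. The precise statement is the following.

**2.2.1. Theorem.** *Assume $\operatorname{cat}X\le m$. For $d\ge2$ and $0<t\le1/100$, we have*
$$\tfrac23\,v_d\,t^d\le m\log4+2(1+t)\sum_{e\ge2d-1}r_et^e .$$

**2.2.2. *The stable Postnikov section.*** We keep the notation of 2.1.2, and write $v=v_d$. Let $E=F_{\le2d-2}$, and let $F'$ be the homotopy fibre of $F\to E$. The homotopy groups of $F'$ are the $\pi_e$ with $e\ge2d-1$.

The space $E$ is $(d-1)$-connected. By Freudenthal's theorem, it is equivalent to $(\Omega\Sigma E)_{\le2d-2}$, which is a loop space. So $H^*(E)$ is a Hopf algebra, and the elements of $H^d(E)=H^d(F)$ are primitive for degree reasons.

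We choose a basis $x_1,\dots,x_v$ of $V_d$ as in 0.4. We let $K_E$ and $K_F$ be the Koszul complexes of this family over $N^*(E)$ and $N^*(F)$. We also put
$$\Pi_0=\prod_{e\ge2d-1}P_{K(\pi_e,e)},\qquad\Pi_1=\prod_{e\ge2d-1}P_{K(\pi_e,e+1)}.$$
The number $P_E(t)$ is finite for $t\le1/4$, by 0.3(a) and lemma 2.1.1.

**2.2.3. Claim:** *For $0<t\le1/4$, we have*
$$P_{K_E}(t)\le P_E(t)\cdot\Bigl(\frac{1+t^{2d-1}}{1+t^d}\Bigr)^{v}.$$

*Proof:* Let $M_j$ be the Koszul complex of $x_1,\dots,x_j$ over $N^*(E)$. Let $S_j=\bigotimes_{i>j}k[x_i]/(x_i^{q_i})$. We show by induction that $H^*(M_j)$ is free over $S_j$. For $j=0$, this is stated in 0.4.

The module $H^*(M_j)$ is an extension of a shift of the kernel of $x_j$ on $H^*(M_{j-1})$ by the cokernel of $x_j$. Both are free over $S_j$, so the induction goes on. The same extension gives
$$P_{M_j}(t)=P_{M_{j-1}}(t)\cdot\frac{1+t^{q_jd-1}}{1+t^d+\dots+t^{(q_j-1)d}},$$
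where the numerator is $1$ if $q_j=\infty$. Since $q_j\ge2$, the fraction is at most $(1+t^{2d-1})/(1+t^d)$.

**2.2.4. Claim:** *We have $P_{K_F}\preccurlyeq P_{K_E}\cdot\Pi_0$.*

*Proof:* Since $E$ is simply connected, the $N^*(E)$-module $N^*(F)$ has a semifree resolution of the form $N^*(E)\otimes H^*(F')$ (*cf*. [10]). Hence $K_F=K_E\otimes_{N^*(E)}N^*(F)$ has an exhaustive increasing filtration with associated graded object $K_E\otimes H^*(F')$. We obtain $P_{K_F}\preccurlyeq P_{K_E}P_{F'}$, and $P_{F'}\preccurlyeq\Pi_0$ by 0.3(a).

**2.2.5. Claim:** *For $0<t<1$, we have*
$$P_F(t)\le4^m\,(1-t^d/4)^{-v}\,P_{K_F}(t).$$

*Proof:* Cover $X$ by open sets $U_0,\dots,U_m$ which are null-homotopic in $X$, and let $F_i\subset F$ be the preimage of $U_i$. By the homotopy lifting property, the inclusion of $F_i$ is homotopic to a map into the fibre $G$. So the classes of $V_d$ vanish on each $F_i$, and theorem 1.1.3 applies. It remains to observe that
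$$\sum_{j\le m}\binom{v+j-1}jt^{jd}\le4^m\sum_{j\ge0}\binom{v+j-1}j(t^d/4)^j=4^m(1-t^d/4)^{-v}.$$

**2.2.6. *Proof of theorem 2.2.1.*** We may assume that the series in the statement converges. Inequality 0.3(b) gives $P_E\preccurlyeq P_F\cdot\Pi_1$. We combine it with the three claims:
$$P_E(t)\le\Pi_0(t)\,\Pi_1(t)\cdot4^m(1-t^d/4)^{-v}\Bigl(\frac{1+t^{2d-1}}{1+t^d}\Bigr)^{v}\cdot P_E(t).$$
The factor $P_E(t)$ is finite and positive, and it cancels. Thus the homotopy groups of degree between $d$ and $2d-2$ disappear from the inequality. We take logarithms and apply lemma 2.1.1 to $\Pi_0$ and $\Pi_1$:
$$v\log\frac{(1+t^d)(1-t^d/4)}{1+t^{2d-1}}\le m\log4+2(1+t)\sum_{e\ge2d-1}r_et^e .$$
For $t\le1/100$ and $d\ge2$, we have
$$\log(1+t^d)\ge0.99\,t^d,\qquad-\log(1-t^d/4)\le0.26\,t^d,\qquad\log(1+t^{2d-1})\le0.01\,t^d .$$
So the left-hand side is at least $\frac23v\,t^d$, as required.

## §3. On growth and Betti numbers

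### 3.1. The ranks of the homotopy groups

All our bounds are deduced from the next statement, in which $X$ need not be finite.

**3.1.1. Theorem.** *Assume $\operatorname{cat}X\le m$ and $\rho>0$. Then*
$$r_e\le5\cdot10^4\,m\,e\,(100/\rho)^e\qquad\text{for all }e\ge2 ,$$
*and*
$$\log P_X(\rho/50000)\le m .$$

Theorem 2.2.1 is useful in a degree $d$ which dominates the lower degrees, so that $v_d$ is comparable to $r_d$, and which also dominates the higher degrees, so that there are few relations. We begin by finding such a degree.

Put $\theta=\rho/100$ and $\mu_e=r_e\theta^e/e$. We may assume that some $r_e$ is non-zero.

**3.1.2. Claim:** *The sequence $\mu_e$ attains its supremum in a degree $d$ such that $v_d\ge r_d/2$.*

*Proof:* Call $d$ a *record* if $\mu_d>0$ and $\mu_d\ge\mu_e$ for all $e<d$. The first degree with $r_d\ne0$ is a record. If $d$ is a record, then $r_e\le\theta^{d-e}r_d$ for $e<d$. Since $\theta\le1/100$, part 2) of lemma 2.1.3 gives
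$$r_d-v_d\le9\,r_d\,\frac{4\theta}{1-4\theta}\le\frac9{24}\,r_d .$$
Hence $v_d\ge r_d/2$. Part 1) of the lemma then gives $\mu_d\le2\,\theta^d\dim H^{d-1}(\Omega X)$.

The right-hand side tends to $0$ as $d\to\infty$, because $\theta<\rho$. But $\mu_d$ is positive and non-decreasing along the records. So there are only finitely many records. The last one has the required properties.

**3.1.3. Claim:** *In this degree, $\mu_d\le5\cdot10^4\,m$.*

*Proof:* Define $\eta\in(0,1)$ by $\eta^{d-1}=1/(50d)$. We record two estimates.

First, $\eta\ge1/100$, since $100^{d-1}\ge50d$.

Second, $\eta=\exp(-x)$ with $x\ge1/(d-1)$, so that $1/(1-\eta)\le1+1/x\le d$. It follows that
$$\sum_{e\ge2d-1}e\,\eta^e=\eta^{2d-1}\Bigl(\frac{2d-1}{1-\eta}+\frac\eta{(1-\eta)^2}\Bigr)\le3d^2\eta^{2d-1}=\frac3{50}\,d\,\eta^d .$$

We apply theorem 2.2.1 with $t=\theta\eta$. Since $v_d\ge r_d/2$, it gives
$$r_dt^d\le5m+7\sum_{e\ge2d-1}r_et^e .$$
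We have $r_dt^d=\mu_d\,d\,\eta^d$, and $r_et^e\le\mu_d\,e\,\eta^e$ for all $e$. Therefore
$$\mu_d\,d\,\eta^d\le5m+\tfrac{21}{50}\,\mu_d\,d\,\eta^d ,$$
and $\mu_d\,d\,\eta^d\le10m$. Finally, $d\,\eta^d=\eta/50\ge1/5000$.

**3.1.4. *Proof of theorem 3.1.1.*** The first inequality is the relation $\mu_e\le\mu_d\le5\cdot10^4m$.

For the second, let $z=1/500$ and $s=\theta z=\rho/50000$. By 0.3(a) and lemma 2.1.1,
$$\log P_X(s)\le2\sum_{e\ge2}r_es^e\le10^5m\sum_{e\ge2}e\,z^e\le10^5m\cdot\frac{2z^2}{(1-z)^2}=\frac{2\cdot10^5}{499^2}\,m\le m .$$

### 3.2. The applications

In this subsection, $X$ is a finite complex of dimension at most $n$, and $b_i=\dim H^i(X)$. With $s=\rho/50000$, paragraph 0.2 and theorem 3.1.1 give
$$P_X(s)\le\exp(n/2).$$

**3.2.1. Theorem.** *We have $\dim H^*(X)\le(10^5/\rho)^n$. If $H^*(X)$ has Poincaré duality, then $\dim H^*(X)\le(400/\sqrt\rho\,)^n$.*

*Proof:* We have $\sum b_i\le s^{-n}P_X(s)$ and $\exp(1/2)<2$. This proves the first inequality.

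Assume $b_i=b_{n'-i}$ for some $n'\le n$. Since $y+y^{-1}\ge2$ for $y>0$, we obtain
$$\sum_ib_i\le\sum_ib_i\,\frac{s^{i-n'/2}+s^{n'/2-i}}2=s^{-n'/2}P_X(s)\le\bigl(50000\exp(1)/\rho\bigr)^{n/2}.$$
The second inequality follows, because $50000\exp(1)<400^2$.

**3.2.2. *The elliptic spaces.*** If $X$ is $k$-elliptic, then $\rho=1$. Moreover, $H^*(X)$ has Poincaré duality, by theorems of Félix, Halperin and Thomas (*cf*. [8], [9], as stated in [18, Theorems 4.4 and 4.5]). Theorem 3.2.1 gives $\dim H^*(X)\le400^n$. This is the first theorem of the introduction.

**3.2.3. *The manifolds of zero entropy.*** Let $M$ be a closed simply connected $n$-manifold with a $C^\infty$ Riemannian metric whose geodesic flow has zero topological entropy. By results of Gromov, Yomdin and Paternain, the Betti numbers of $\Omega M$ over any field grow subexponentially (*cf*. [23, Chapter 5]). So $\rho=1$, and theorem 3.2.1 gives $\dim H^*(M;k)\le400^n$ for every field $k$.

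The minimal number of generators of a finitely generated abelian group $\pi$ is the maximum of the numbers $\dim\pi\otimes\mathbb F_p$. Consequently, each group $H_i(M;\mathbb Z)$ is generated by at most $400^n$ elements.

**3.2.4. Theorem.** *Fix $n$, a prime $p$ and $\rho_0>0$. As $X$ ranges over the simply connected finite complexes of dimension at most $n$ with $\rho\ge\rho_0$ over $\mathbb F_p$, the associative dg-algebras $N^*(X)$ fall into finitely many quasi-isomorphism classes. Hence only finitely many series $P_{\Omega X}$ occur.*

*Proof:* By theorem 3.2.1, the dimension of $H^*(X)$ is bounded. The quasi-isomorphism class of $N^*(X)$ is determined by a minimal $A_\infty$-structure on the reduced cohomology (*cf*. [19]). This cohomology is concentrated in degrees $2,\dots,n$, and the operation $m_j$ has degree $2-j$. So $m_j=0$ for $j>n-2$. Over a finite field, there are finitely many choices for the remaining operations.

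The last statement follows from the Eilenberg-Moore isomorphism $H^*(\Omega X)\cong\operatorname{Tor}^{N^*(X)}(k,k)$.

For $\rho_0=1/2$, we find that $\rho$ takes finitely many values in $[1/2,1]$. This gives the constant $\varepsilon(n,p)$ and completes the proof of the last theorem of the introduction.

**3.2.5. *Remark.*** Theorem 3.2.4 does not extend to homotopy types, even after completion at $p$. The $S^3$-bundles over $S^4$ with Euler classes $p^f$, for $f\ge1$, are elliptic manifolds of dimension $7$, and their groups $H^4(-;\mathbb Z)=\mathbb Z/p^f$ are pairwise distinct.

## References

1. D. Anick, *Hopf algebras up to homotopy*, J. Amer. Math. Soc. **2** (1989), 417-453.
2. C. Berger, B. Fresse, *Combinatorial operad actions on cochains*, Math. Proc. Cambridge Philos. Soc. **137** (2004), 135-174.
3. R. Burklund, *How big are the stable homotopy groups of spheres?*, with an appendix joint with A. Senger, preprint arXiv:2203.00670 (2022).
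4. H. Cartan, Algèbres d'Eilenberg-Mac Lane et homotopie, Séminaire Henri Cartan **7**, 1954-1955.
5. O. Cornea, G. Lupton, J. Oprea, D. Tanré, Lusternik-Schnirelmann category, Mathematical Surveys and Monographs **103**, Amer. Math. Soc., 2003.
6. Y. Félix, S. Halperin, *Rational L.-S. category and its applications*, Trans. Amer. Math. Soc. **273** (1982), 1-37.
7. Y. Félix, S. Halperin, J.-M. Lemaire, J.-C. Thomas, *Mod $p$ loop space homology*, Invent. Math. **95** (1989), 247-262.
8. Y. Félix, S. Halperin, J.-C. Thomas, *Gorenstein spaces*, Adv. Math. **71** (1988), 92-112.
9. Y. Félix, S. Halperin, J.-C. Thomas, *Elliptic Hopf algebras*, J. London Math. Soc. **43** (1991), 545-555.
10. Y. Félix, S. Halperin, J.-C. Thomas, *Differential graded algebras in topology*, in "Handbook of algebraic topology", North-Holland (1995), 829-865.
11. Y. Félix, J.-C. Thomas, *The radius of convergence of Poincaré series of loop spaces*, Invent. Math. **68** (1982), 257-274.
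12. J. Friedlander, S. Halperin, *An arithmetic characterization of the rational homotopy groups of certain spaces*, Invent. Math. **53** (1979), 117-133.
13. M. Ginsburg, *On the Lusternik-Schnirelmann category*, Ann. of Math. **77** (1963), 538-551.
14. M. Gromov, *Curvature, diameter and Betti numbers*, Comment. Math. Helv. **56** (1981), 179-195.
15. K. Grove, S. Halperin, *Contributions of rational homotopy theory to global problems in geometry*, Publ. Math. IHES **56** (1982), 171-177.
16. S. Halperin, *Rational homotopy and torus actions*, in "Aspects of topology", London Math. Soc. Lecture Note Series **93** (1985), 293-306.
17. H.-W. Henn, *On the growth of homotopy groups*, Manuscripta Math. **56** (1986), 235-245.
18. J.D.S. Jones, J. McCleary, *String homology, and closed geodesics on manifolds which are elliptic spaces*, arXiv:1409.8643 (2014).
19. T. Kadeishvili, *On the homology theory of fibre spaces*, Russian Math. Surveys **35** (1980), 231-238.
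20. I. Kriz, J.P. May, Operads, algebras, modules and motives, Astérisque **233**, 1995.
21. J. Lurie, Higher algebra, 2017.
22. J. Milnor, J. Moore, *On the structure of Hopf algebras*, Ann. of Math. **81** (1965), 211-264.
23. G. Paternain, Geodesic flows, Progress in Mathematics **180**, Birkhäuser, 1999.
24. J.-P. Serre, *Cohomologie modulo 2 des complexes d'Eilenberg-MacLane*, Comment. Math. Helv. **27** (1953), 198-232.
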